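\documentclass{amsart}
\usepackage[round,authoryear]{natbib}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\norm}{Norm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{\upsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[The equation $x^{2\ell}+y^{2m}=z^p$ for almost all $p$]
{Signs of cyclotomic units and the generalized Fermat equation
$x^{2\ell}+y^{2m}=z^p$\\ for almost all primes $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

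\begin{abstract}
We show that for every $p$ in a set of primes of density $1$, the equation
$x^{2\ell}+y^{2m}=z^p$ has no non-trivial primitive solutions once the primes
$\ell$, $m$ exceed an effectively computable constant depending on $p$.
For these $p$ it therefore has only finitely many such solutions as
$\ell$, $m\ge 2$ both vary. The set of primes is given by explicit elementary
conditions, and no modular forms need to be calculated. The proof uses a family
of Frey curves over $\Q(\zeta_p)^+$, together with Hilbert reciprocity, to
locate a level-lowered elliptic curve at all the real places.
\end{abstract}
\maketitle

\section{Introduction}

An integer solution to the \textbf{generalized Fermat equation}
$x^r+y^s=z^t$ of signature $(r,s,t)$ is \textbf{primitive} if
$\gcd(x,y,z)=1$, and \textbf{non-trivial} if $xyz\ne0$. Suppose
$1/r+1/s+1/t<1$. By a theorem of \citet{DG}, each such signature has only
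finitely many primitive solutions. Conjecturally, only finitely many non-trivial
primitive triples $(x^r,y^s,z^t)$ arise from all these signatures together.
Beginning with \citet{Wiles}, a number of infinite families of signatures have
been settled; see \citep{BCDY} for a survey.

This paper concerns the equation
\begin{equation}\label{eqn:main}
x^{2\ell}+y^{2m}=z^p .
\end{equation}
\citet{Bennett} solved it for $p=5$ and $\ell=m$. \citet{AS} proved that it has
no non-trivial primitive solutions for primes $3\le p\le 13$ and $\ell$,
$m\ge5$, leaving aside the exponent $7$ when $p=13$. That exception was removed
by \citet{BCDDF}, and \citet{MJ} dealt with $p=17$ for $\ell$, $m\ne5$.
The work for $p\ge 7$ rests on calculations in spaces of Hilbert modular forms,
whose dimensions grow very quickly with $p$. For general $p$, Anni and Siksek
exclude solutions with $\ell$, $m$ beyond an ineffective bound, on the
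assumption that certain elliptic curves of small conductor do not exist over
$\Q(\zeta_p)^+$ or over its subfield of index $2$.
Our main result is unconditional and effective, and it covers almost all $p$.

\begin{thm}\label{thm:1}
There is a set $\cP$ of primes, of natural density $1$, with the following
property. For each $p\in\cP$ there is an effectively computable constant $C_p$
such that \eqref{eqn:main} has no non-trivial primitive solutions for primes
$\ell$, $m>C_p$.
\end{thm}

\begin{cor}\label{cor:finite}
Let $p\in\cP$. There are only finitely many tuples $(x,y,z,\ell,m)$ in which
$\ell$, $m\ge2$ are integers and $(x,y,z)$ is a non-trivial primitive solution
to \eqref{eqn:main}.
\end{cor}

The set $\cP$ is explicit. Put $\zeta=\exp(2\pi i/p)$, $d=(p-1)/2$ and
$K=\Q(\zeta+\zeta^{-1})$. Let $\sigma_j$ be the automorphism of $K$ taking
$\zeta+\zeta^{-1}$ to $\zeta^j+\zeta^{-j}$. Consider the following conditions.
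\begin{enumerate}
\item[(a)] For each $1\le J\le d$ there is a unit $u$ of $\OO_K$ with
$\prod_{j=J}^{d}\sigma_j(u)<0$.
\item[(b)] For each of the intervals $I=(\frac14,\frac12)$ and
$I=(\frac14,\frac13)$ there is an integer $r$ prime to $p$ such that
$\#\{j\in\Z : j/p\in I,\ \cos(2\pi rj/p)>0\}$ is odd.
\item[(c)] There is a prime $q\equiv 2p+1\pmod{4p}$ with $q<p^2/4$.
\end{enumerate}
We call a prime $p\ge11$ \textbf{admissible} if it satisfies (a) and, in case
$p\equiv\pm1\pmod 8$, also (b) and (c).

\begin{thm}\label{thm:2}
The conclusion of Theorem~\ref{thm:1} holds for every admissible prime $p$.
\end{thm}

We show in Section~\ref{sec:density} that almost all primes are admissible,
as are $19$, $23$ and $29$. Theorem~\ref{thm:2} is a consequence of the
following statement, in which only one exponent is large. If
$p\equiv\pm1\pmod 8$ we let $q$ be the least prime as in (c), and otherwise we
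put $q=3$.

\begin{thm}\label{thm:3}
Let $p$ be admissible. There is an effectively computable constant $C_p$ such
that, for any prime $m>C_p$, every non-trivial primitive solution to
\begin{equation}\label{eqn:one}
x^2+y^{2m}=z^p
\end{equation}
satisfies $\gcd(y,3q)=1$. If moreover $p\nmid y$, then $\gcd(x,3q)>1$.
\end{thm}

We begin with the descent of \citet{AS}, and attach to it Frey curves over $K$
of the type used for signature $(m,m,2)$ in \citep{BS}
(Section~\ref{sec:Frey}). As in \citep{FS}, level lowering for large $m$ leads
to an elliptic curve $F/K$ with good reduction outside $2p$. We cannot hope to
show that $F$ does not exist, since the trivial solution $(0,1,1)$ gives such a
curve. Instead we determine the signs of its coefficients at the real places
(Section~\ref{sec:closer}). A congruence modulo $m$ says nothing about these
signs directly. However, by comparing point counts modulo $4$ across the whole
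family of Frey curves, we find that the embeddings at which the sign is wrong
form a block $\sigma_J,\dotsc,\sigma_d$. Hilbert reciprocity and (a) force this
block to be empty. When $y$ is odd we then obtain a unit with all its conjugates
in $(0,1]$, and this identifies $F$. When $y$ is even we need a second
application of reciprocity (Section~\ref{sec:proof}).

Quadratic reciprocity was combined with the modular method over $\Q$ by
\citet{CS}, and by \citet{Dahmen}, who studied \eqref{eqn:one} for $p=3$. The use
of unramified quadratic extensions to constrain level-lowered curves is in the
spirit of \citet{FKS}.

\section{Cyclotomic Preliminaries}

Let $p\ge11$ be prime, and let $\fp$ be the prime of $K$ above $p$. For
$p\nmid j$ write
\[
\theta_j=\zeta^j+\zeta^{-j},\qquad \tau_j=\tan\frac{\pi j}{p},\qquad
T_j=\tau_j^2=\frac{2-\theta_j}{2+\theta_j}
=-\left(\frac{\zeta^j-1}{\zeta^j+1}\right)^2 .
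\]
Recall \citep[Lemma 3.1]{AS} that $2+\theta_j$ is a unit, and that $2-\theta_j$
and $\theta_j-\theta_k$ generate $\fp$ for $1\le j<k\le d$. Hence $T_j$ is a
totally positive generator of $\fp$, and
\[
\delta_{jk}=\frac{T_k-T_j}{T_1}
=\frac{4(\theta_j-\theta_k)}{T_1(2+\theta_j)(2+\theta_k)}
\qquad (1\le j<k\le d)
\]
is $4$ times a unit. As a real number, $\delta_{jk}$ is positive. The ratios
$\tau_j/\tau_k$ are real elements of $\Q(\zeta)$, so all the $T_j$ lie in one
square class of $K$. We put
\[
L=K(\tau_1),\qquad M=L(i)=\Q(\zeta,i).
\]
The field $L$ is totally real, and $L/K$ is ramified at $\fp$.

\begin{lem}\label{lem:rec}
Let $\kappa$ be a non-zero element of a totally real field $N$, such that
$N(\sqrt{\kappa})/N$ is unramified at all finite places. Then every unit $u$ of
$N$ is negative at an even number of the real places where $\kappa$ is negative.
\end{lem}
\begin{proof}
The Hilbert symbol $(\kappa,u)$ is trivial at each finite place. Now apply the
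product formula.
\end{proof}

\section{Elliptic Curves with a Point of Order $2$}

We write
\[
E(A,B)\;:\;Y^2=X(X^2+2AX+B),\qquad D=A^2-B .
\]
The usual invariants are
\begin{equation}\label{eqn:inv}
\begin{gathered}
c_4=16(A^2+3D)=16(B+4D),\qquad c_6=64A(A^2-9D),\\
\Delta=64B^2D,\qquad j(E)=64(B+4D)^3/(B^2D).
\end{gathered}
\end{equation}
The quotient by $(0,0)$ is $E(-2A,4D)$, so this isogeny replaces $(B,D)$ by
$(4D,4B)$. By \eqref{eqn:inv}, the reduction at a prime of odd residue
characteristic is potentially good if and only if $B$ and $D$ have the same
valuation. If the reduction is good, this valuation is divisible by $4$, and we
may rescale locally so that $B$ and $D$ are units.

\begin{lem}\label{lem:count}
Let $E=E(A,B)$ be an elliptic curve over a finite field $\F$ of odd
characteristic.
\begin{enumerate}
\item[(i)] $\#E(\F)\equiv2\pmod4$ if and only if $B$ and $D$ are both
non-squares.
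\item[(ii)] Suppose that $-1$ is a square, $B$ is a non-square and $D=s^2$ with
$s\in\F$. Then $8\mid\#E(\F)$ if and only if $2s$ is a square.
\end{enumerate}
\end{lem}
\begin{proof}
If $D$ or $B$ is a square, then $E$ or its quotient by $(0,0)$ has full
$2$-torsion. If $D$ is a non-square and $4\mid\#E(\F)$, then $(0,0)=2P$ with
$P\in E(\F)$, and $X(P)^2=B$. This gives (i).

In (ii) the cubic has roots $0$, $-A\pm s$. We have $8\mid\#E(\F)$ if and only if
some point of order $2$ is a double. As $-1$ is a square, this means that at
least two of the root differences $-A+s$, $-A-s$, $2s$ are squares. Exactly one
of the first two is a square, since their product is $B$.
\end{proof}

Let $U$ be the maximal unramified extension of $\Q_2$, with $\ord(2)=1$, and let
$\omega\in U$ be a primitive cube root of unity. For a unit $u$ of $U$, with
residue $\bar u$ and Teichm\"uller representative $[\bar u]$, define
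$e(u)\in\overline{\F}_2$ by $u\equiv[\bar u](1+2e(u))\pmod 4$. Units congruent to
$1$ modulo $4$ are squares in $U$, so $e$ is a homomorphism whose kernel is the
group of square units. We have $e(-1)=1$. If $u$, $v$, $u+v$ are units, then
$[\bar u+\bar v]\equiv([\sqrt{\bar u}]+[\sqrt{\bar v}])^2\pmod4$, and therefore
\begin{equation}\label{eqn:e}
(\bar u+\bar v)\,e(u+v)=\bar u\,e(u)+\bar v\,e(v)+\sqrt{\bar u\bar v}.
\end{equation}
In particular $e(\omega-1)=\bar\omega^2$ and $e(\omega^2-1)=\bar\omega$. Thus
\[
U_0=U\big(\sqrt{\omega-1},\sqrt{\omega^2-1}\big)
\]
is biquadratic over $U$, and a unit $u$ of $U$ becomes a square in $U_0$ exactly
when $e(u)\in\F_4$.

\begin{lem}\label{lem:two}
Let $E=E(A,B)$ be an elliptic curve over $U$ with $D=-s^2$, where $s\in U$. Put
$w=A/s$.
\begin{enumerate}
\item[(i)] $E$ has potentially multiplicative reduction if and only if
$\ord(w)\le-4$. In this case $\ord(j(E))=6+2\ord(w)$, and $E$ is the quadratic
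twist of a Tate curve by $-A$.
\item[(ii)] The $X$-coordinates of the points of order $3$ generate $U_0$ if and
only if $\ord(w)\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $B=s^2(1+w^2)$ and $j(E)=-64(w^2-3)^3/(1+w^2)^2$. If $\ord(w)\ge0$, then
$\ord(1+w^2)$ is $1$ when $\bar w=1$ and is $0$ otherwise, so $\ord(j(E))>0$.
If $\ord(w)<0$, then $\ord(j(E))=6+2\ord(w)$, and by \eqref{eqn:inv} the element
$-c_4/c_6$ is $-A$ times a square. Part (i) follows from
\citep[Theorem V.5.3]{Sil}.

Translate the four roots $X_i$ of the $3$-division polynomial so that their sum
is zero. The resolvent cubic shows that the three numbers $36(X_1+X_i)^2$,
$i\ne 1$, are the values of $c_4-12\Delta^{1/3}$. Letting $\gamma$ run through the
cube roots of $1+w^2$, we have $\Delta^{1/3}=-4s^2\gamma^2$ and
\[
c_4-12\Delta^{1/3}=16s^2(\gamma^3+3\gamma^2-4)=16s^2(\gamma+2)^2(\gamma-1).
\]
Here $\gamma\ne-2$, because $-1$ is not a square in $U$. So the field in (ii) is
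generated by the square roots of the three numbers $\gamma-1$. The product of
these numbers is $w^2$. If $\ord(w)\ge1$, then the $\gamma$ lie in $U$ and are
congruent to $1$, $\omega$, $\omega^2$ modulo $4$, so the field is $U_0$.

Conversely, suppose that the field is $U_0$ and that $\ord(w)\le0$. Then the
$\gamma$ lie in $U$, and the $\gamma-1$ represent the three non-trivial square
classes that become trivial in $U_0$. If $\ord(w)<0$, then
$3\ord(\gamma)=2\ord(w)$ gives $\ord(\gamma)\le-2$. So $\gamma-1$ lies in the
square class of $\gamma^3=w^2(1+w^{-2})$, which is trivial. Hence $w$ is a unit.
Also $\bar w\ne1$, since $3\mid\ord(1+w^2)$. Thus $\gamma$ and $\gamma-1$ are
units.

Write $\bar\gamma=g^2$, so that $\bar w=1+g^3$. By \eqref{eqn:e} we have
$e(\gamma)=e(1+w^2)=(1+g^3)/g^6$, and then
\[
(1+g^2)\,e(\gamma-1)=\frac{1+g^3}{g^4}+1+g=\frac{(1+g^2)(1+g^2+g^3)}{g^4}.
\]
So $e(\gamma-1)=h^4+h^2+h$ with $h=1/g$. The three values of $e(\gamma-1)$ are
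therefore $(h^4+h)\bar\omega^i+h^2\bar\omega^{2i}$ for $i=0,1,2$, and their second
elementary symmetric function is $(h^4+h)h^2$. But these values are $1$,
$\bar\omega$, $\bar\omega^2$, for which that function vanishes. Hence $h^3=1$ and
$\bar w=0$, a contradiction.
\end{proof}

\section{The Descent and the Frey Curves}\label{sec:Frey}

Until the end of the proof of Theorem~\ref{thm:3}, the prime $p$ is admissible,
$m>p$ is prime, and $(x,y,z)$ is a non-trivial primitive solution to
\eqref{eqn:one}. Reducing modulo $4$ shows that $z$ is odd. Factoring in $\Z[i]$
gives $y^m+xi=(b+ai)^p$, where $a$, $b$ are coprime integers of opposite parity.
Thus $a\mid x$, and taking real parts gives
\begin{equation}\label{eqn:factor}
y^m=b\prod_{j=1}^d\beta_j,\qquad \beta_j=b^2-T_ja^2 .
\end{equation}
The $\beta_j$ are prime to $2$, so $\ord_2(b)=m\ord_2(y)$. A prime $\fq\nmid2p$
dividing two of $b,\beta_1,\dotsc,\beta_d$ would divide both $a$ and $b$. So these
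factors are pairwise coprime outside $2p$, and their valuations there are
multiples of $m$. If $p\nmid y$, they are all prime to $\fp$.

We use Frey curves $E_j$ (for $1\le j\le d$) and $E_{jk}$ (for $1\le j<k\le d$).
They are the curves $E(A,B)$ over $K$ given by the following table.
\[
\begin{array}{c|ccc}
 & A & B & D\\ \hline
E_j & T_ja & -T_j\beta_j & T_jb^2\\
E_{jk} & \delta_{jk}b & \delta_{jk}\beta_jT_k/T_1 & -\delta_{jk}\beta_kT_j/T_1
\end{array}
\]
The last entry comes from $T_k\beta_j-T_j\beta_k=(T_k-T_j)b^2$. By
\eqref{eqn:inv}, these models are minimal and semistable at every $\fq\nmid2p$,
with $m\mid\ord_\fq(\Delta)$. If $p\nmid y$, then $E_{jk}$ has good reduction at
$\fp$. Note also that $E_j=\sigma_j(E_1)$.

We next fix some data depending only on $p$. Let $\cF$ be the set of Hilbert
newforms over $K$ of parallel weight $2$, trivial character and level dividing
$2^8\fp^2$. It is finite and computable \citep{DV}. For $\ff\in\cF$ with rational
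eigenvalues, fix a model $\rho_{\ff,2}:G_K\to\GL_2(\Z_2)$ of its $2$-adic
representation. Let $\Omega$ be the compositum of the fields cut out by these
representations modulo $4$, and of the fields $K(\sqrt c)$ for all $c\in K^*$
having even valuation outside $2p$. Write $\Gamma=\Gal(\Omega/K)$, and let
$\chi_c:\Gamma\to\{\pm1\}$ be the character corresponding to $\sqrt c$. Note that
$M\subseteq\Omega$.

Choose $Z$ so large that the primes $\fq\nmid2p$ of $K$ of norm at most $Z$
include
\begin{itemize}
\item the primes above $3q$;
\item a prime with Frobenius in each conjugacy class of $\Gamma$;
\item for each irrational $\ff\in\cF$, a prime with $a_\fq(\ff)\notin\Z$.
\end{itemize}
We call the primes $\fq\nmid 2p$ of norm at most $Z$ \textbf{test primes}. They
are permuted by $\Gal(K/\Q)$. As $\Omega$ has effectively bounded degree and is
unramified at the finite places outside $2p$, the effective Chebotarev theorem
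shows that $Z$ can be chosen effectively.

\begin{lem}\label{lem:ll}
There is an effectively computable $C_p$ such that the following holds for
$m>C_p$ and each Frey curve $E$. There is a form $\ff\in\cF$ with rational
eigenvalues, whose level divides the conductor of $E$, such that
$\rb_{E,m}\sim\rb_{\ff,m}$. Moreover, at every test prime $\fq$ the curve $E$ has
good reduction and $a_\fq(E)=a_\fq(\ff)$.
\end{lem}
\begin{proof}
\citet{Yoshikawa} proves that every elliptic curve over a real abelian field
unramified at $3$, $5$ and $7$ is modular, so $E$ is modular. Since $K$ is Galois
and totally real and $E$ is semistable above $m$, the representation $\rb_{E,m}$
is irreducible for $m$ beyond an effective bound depending on $K$
\citep[Theorem 2]{FSirred}. We may therefore apply level lowering, in the form
given in \citep[Theorem 7]{FS}. This removes from the conductor the
multiplicative primes at which $m$ divides the valuation of the minimal
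discriminant. We obtain $\rb_{E,m}\sim\rb_{\ff,\lambda}$, where $\lambda\mid m$,
and where the level of $\ff$ divides the conductor of $E$ and is supported on
$2\fp$. As $2$ is unramified in $K$, this level divides $2^8\fp^2$.

Let $\fq$ be a test prime and suppose $m>Z$. If $E$ has good reduction at $\fq$,
then $\lambda$ divides $a_\fq(\ff)-a_\fq(E)$. Otherwise it divides one of
$a_\fq(\ff)\pm(\norm\fq+1)$. All conjugates of $a_\fq(\ff)$ have absolute value at
most $2\sqrt{\norm\fq}$. So these algebraic integers have effectively bounded
norm, and the last two are non-zero. For large $m$ it follows that the reduction
is good and that $a_\fq(\ff)=a_\fq(E)$. By the choice of $Z$, the form $\ff$ is
rational.
\end{proof}

From now on we suppose $m>C_p$. We enlarge $C_p$ so that it exceeds $2^{8d}$.

\section{A Closer Look at the Case $p\nmid y$}\label{sec:closer}

In this section we suppose that $p\nmid y$. For $\fq\mid2$ we regard $K_\fq$ as a
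subfield of $U$. Since $\zeta\in U$, each $-T_j$ is a square in $U$.

\begin{lem}\label{lem:F}
There is an elliptic curve $F_1=E(A_1',B_1')$ over $K$, with good reduction
outside $2p$ and with the same number of points as $E_1$ modulo each test prime,
that has the following properties. We write $D_1'=A_1'^2-B_1'$.
\begin{enumerate}
\item[(i)] $D_1'=T_1b_1'^2$ and $B_1'=-T_1\kappa_1$, where $b_1'$,
$\kappa_1\in K^*$ and $K(\sqrt{\kappa_1})/K$ is unramified at all finite places.
\item[(ii)] If $y$ is odd, then $B_1'/D_1'$ is a unit of $\OO_K$.
\item[(iii)] If $y$ is even, then for each $\fq\mid2$ the element $B_1'$ is a
square in $K_\fq$, and $A_1'T_1a$ is a square in $U$.
\end{enumerate}
\end{lem}
\begin{proof}
We shall use the following fact \citep{ST}. If an elliptic curve has potentially
good reduction, then the kernel of the action of inertia on its $n$-torsion is the
same for all $n\ge3$ prime to the residue characteristic.

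\emph{Existence.} Let $\fq\mid2$. Lemma~\ref{lem:two} applies to $E_1$, with
$\ord(w)=\ord_2(a)-\ord_2(b)$. If $y$ is even, then $\ord(j(E_1))$ is negative and
prime to $m$, so $\rb_{E_1,m}(I_\fq)$ has order divisible by $m$. If $y$ is odd,
then $\ord(w)\ge1$ and the reduction is potentially good. The image of $I_\fq$ in
$\SL_2(\F_3)$ then has projective image $\Gal(U_0/U)$, so $\rb_{E_1,m}(I_\fq)$ is
the quaternion group of order $8$.

Let $\ff$ be the form attached to $E_1$ by Lemma~\ref{lem:ll}. If $\ff$ were
principal series at $\fq$, then $\rb_{\ff,m}(I_\fq)$ would be abelian of order at
most $2^{8d}<m$. So $\ff$ is discrete series at $\fq$. A rational newform of
parallel weight $2$ that is discrete series at a finite place corresponds to an
elliptic curve; see \citep{Blasius}. We obtain $F/K$ with good reduction outside
$2p$, with $\rb_{F,m}\sim\rb_{E_1,m}$, and with $a_\fq(F)=a_\fq(E_1)$ at all test
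primes. These traces are even, so the image of $\rb_{F,2}$, which is a quotient of
$\Gamma$, has no element of order $3$. Hence $F$ has a $K$-rational point of order
$2$. Write $F=E(A',B')$ and $D'=A'^2-B'$. Outside $2p$, the valuations of $B'$ and
$D'$ are equal and divisible by $4$.

\emph{The prime $\fp$.} For $E_1$ we have $\ord_\fp(B)=\ord_\fp(D)=1$. So the
reduction is potentially good, $\ord_\fp(\Delta)=3$, and $\rb_{E_1,m}(I_\fp)$ has
order $4$. Hence $F$ also has potentially good reduction at $\fp$, and its
discriminant has odd valuation. Thus $\ord_\fp(B')=\ord_\fp(D')$ is odd.

In particular the set $\{g\in\Gamma:\chi_{B'}(g)=\chi_{D'}(g)=-1\}$ is non-empty.
Applying Lemma~\ref{lem:count}(i) to $E_1$ and $F$ at the test primes shows that
$\chi_{T_1}=-1$ on this set. It follows that $\chi_{T_1}$ equals $\chi_{B'}$ or
$\chi_{D'}$. After replacing $F$ by its quotient by $(0,0)$ if necessary, we may
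suppose that $D'/T_1$ is a square. We call this curve $F_1$ and put
$\kappa_1=-B'/T_1$. Then $\kappa_1$ has even valuation at all primes not dividing
$2$, and $B'/D'$ is a unit at these primes.

\emph{The primes above $2$.} Now $-D'=s'^2$ with $s'\in U$, so
Lemma~\ref{lem:two} applies to $F_1$ with $w'=A'/s'$.

Suppose $y$ is odd. Then inertia acts on $F_1[m]$ through the quaternion group, so
$F_1$ has potentially good reduction and $U(F_1[3])=U(E_1[3])$. For both curves,
the $X$-coordinates generate the fixed field of the centre of the quaternion
group. By Lemma~\ref{lem:two}(ii) we get $\ord(w')\ge1$. Hence $-B'/D'=1+w'^2$ is
a square unit in $U$. This proves (ii), and shows that $B'$ is a square in $U$.

Suppose $y$ is even. Then $F_1$ has potentially multiplicative reduction, so
$\ord(w')\le-4$ and $B'=A'^2(1+w'^{-2})$ is a square in $K_\fq$. The quadratic
character by which either curve is a twist of a Tate curve over $U$ can be read
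off from the action of $I_\fq$ on its $m$-torsion. By Lemma~\ref{lem:two}(i), the
elements $-A'$ and $-T_1a$ therefore lie in the same square class of $U$. This
proves (iii).

In both cases $\kappa_1$ is a square in $U$, which completes the proof of (i).
\end{proof}

Define $F_j$, $A_j'$, $B_j'$, $b_j'$, $\kappa_j$ by applying $\sigma_j$. Then
Lemma~\ref{lem:F} holds with the index $1$ replaced by $j$. Comparing $E_j$ with
$F_j$ by Lemma~\ref{lem:count}(i), we see that for any test prime $\fq$,
\begin{equation}\label{eqn:inert}
\text{if $T_1$ is not a square in $K_\fq$, then $\beta_j\kappa_j$ is a square in
$K_\fq$.}
\end{equation}
The curves $E_{jk}$ allow us to pass from these primes to the remaining test
primes, and also to the real places.

\begin{lem}\label{lem:pairs}
Let $1\le j<k\le d$ and write $\delta=\delta_{jk}$.
\begin{enumerate}
\item[(i)] Let $\fq$ be a test prime. Then $\delta\beta_j$ and $-\delta\beta_k$
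are both non-squares in $K_\fq$ if and only if $\delta\kappa_j$ and
$-\delta\kappa_k$ are both non-squares in $K_\fq$.
\item[(ii)] If $\kappa_j<0$, then $\kappa_k<0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\ff$ be the form attached to $E_{jk}$ by Lemma~\ref{lem:ll}. Consider the
following two properties of $g\in\Gamma$:
\[
P(g):\ \det(1-\rho_{\ff,2}(g))\equiv2\pmod4,\qquad
Q(g):\ \chi_{\delta\kappa_j}(g)=\chi_{-\delta\kappa_k}(g)=-1 .
\]
Let $g$ be a Frobenius element at a test prime $\fq$. By
Lemma~\ref{lem:count}(i), $P(g)$ holds exactly when $\delta\beta_j$ and
$-\delta\beta_k$ are non-squares in $K_\fq$. So \eqref{eqn:inert} shows that
$P(g)$ and $Q(g)$ are equivalent whenever $\chi_{T_1}(g)=-1$.

Since $T_1$ generates $\fp$, there is an element $\iota$ of an inertia group at
$\fp$ with $\chi_{T_1}(\iota)=-1$. The level of $\ff$ is prime to $\fp$, and
$\delta$, $\kappa_j$, $\kappa_k$ have even valuation at $\fp$. So replacing $g$ by
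$g\iota$ changes neither $P$ nor $Q$. Hence $P(g)$ and $Q(g)$ are equivalent for
all $g\in\Gamma$, and (i) follows.

Finally let $g$ be complex conjugation. Then $\rho_{\ff,2}(g)$ has eigenvalue $1$,
so $P(g)$ is false. Thus $\delta\kappa_j$ and $-\delta\kappa_k$ are not both
negative. As $\delta>0$, this is (ii).
\end{proof}

\begin{lem}\label{lem:pos}
The $\kappa_j$ are totally positive.
\end{lem}
\begin{proof}
Otherwise Lemma~\ref{lem:pairs}(ii) shows that
$\{j:\sigma_j(\kappa_1)<0\}=\{J,\dotsc,d\}$ for some $1\le J\le d$. By
Lemmas~\ref{lem:rec} and~\ref{lem:F}(i), every unit $u$ then satisfies
$\prod_{j=J}^d\sigma_j(u)>0$. This contradicts (a).
\end{proof}

\section{Proof of Theorems~\ref{thm:2} and~\ref{thm:3}}\label{sec:proof}

\subsection*{Proof of Theorem~\ref{thm:3}}
By Lemma~\ref{lem:ll}, all the $E_j$ have good reduction above $3q$. So $b$ and
the $\beta_j$ are prime to $3q$, and \eqref{eqn:factor} gives $\gcd(y,3q)=1$. Now
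suppose $p\nmid y$. As $a\mid x$, it is enough to show that $3\mid a$ or
$q\mid a$.

\medskip
\noindent\textbf{Case I: $y$ is odd.}
By Lemma~\ref{lem:F}(ii),
\[
\nu=-\frac{B_1'}{D_1'}=\frac{\kappa_1}{b_1'^2}=1-\frac{A_1'^2}{T_1b_1'^2}
\]
is a unit. By Lemma~\ref{lem:pos} all its conjugates lie in $(0,1]$. Their product
is $1$, so $\nu=1$ and $A_1'=0$. Thus $j(F_1)=1728$, and $F_1$ has supersingular
reduction at any $\fq\mid3$. Since $\fq$ is a test prime, so does $E_1$. In
characteristic $3$ the Hasse invariant of $E(A,B)$ is $2A$. Hence $3\mid a$.

\medskip

For the rest of the proof $y$ is even. By Lemmas~\ref{lem:F}(i) and~\ref{lem:pos},
the norm of $\kappa_1$ is a square in $\Q$. By Lemma~\ref{lem:F}(iii), the norm of
$-T_1\kappa_1$ is a square in $\Q_2$. So $\norm_{K/\Q}(-T_1)=(-1)^dp$ is a square
in $\Q_2$. Therefore $p\equiv\pm1\pmod8$, and conditions (b) and (c) are
available.

\medskip
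\noindent\textbf{Case II: $y$ is even and $\kappa_1$ is a square in $K$.}
Let $\fq\mid q$. As $q\equiv1\pmod p$, we have $\F_\fq=\F_q$ and $-T_1$ is a square
modulo $\fq$. As $q\equiv3\pmod4$, it follows that $T_1$ is not. By
\eqref{eqn:inert}, every $\beta_j$ is a non-zero square modulo $\fq$. Put
\[
G(X)=b^2(X+1)^2+a^2(X-1)^2 .
\]
Then $G(1)=4b^2$ and $G(\zeta^{\pm j})=(\zeta^{\pm j}+1)^2\beta_j$. So $G$ takes
non-zero square values on all of $\mu_p\subset\F_q^*$.

Suppose $q\nmid a$. The leading and constant coefficients of $G$ equal $a^2+b^2$,
which is prime to $q$, and the discriminant is $-16a^2b^2$. So $G$ has two
distinct non-zero roots in $\overline{\F}_q$. Let $n=(q-1)/p$, and let $\psi$ run
through the $n$ characters of $\F_q^*$ that are trivial on $\mu_p$. Weil's bound
for multiplicative character sums gives
\[
p=\sum_{t\in\mu_p}\left(\frac{G(t)}{q}\right)
=\frac1n\sum_{\psi}\sum_{t\in\F_q^*}\psi(t)\left(\frac{G(t)}{q}\right)
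\le2\sqrt q .
\]
This contradicts (c). Hence $q\mid a$.

\medskip
\noindent\textbf{Case III: $y$ is even and $\kappa_1$ is not a square in $K$.}
We show that this case does not occur. Write $\delta=\delta_{12}$. At each real
place $\delta$ has the sign of $\theta_1-\theta_2=(2-\theta_1)(1+\theta_1)$, and so
that of $1+\theta_1$. In particular it takes both signs. The elements of $K^*$
that are squares in $M$ are $\pm1$, $\pm T_1$ times squares, and each of these has
constant sign. It follows that none of $\kappa_1$, $\kappa_2$, $\delta\kappa_1$,
$\delta\kappa_2$ is a square in $M$. As a group is not the union of two proper
subgroups, the set
\[
W=\{g\in\Gal(\Omega/M)\;:\;\chi_\delta(g)=1,\ \
\chi_{\kappa_1}(g)=\chi_{\kappa_2}(g)=-1\}
\]
is non-empty.

Let $g\in W$ be a Frobenius element at a test prime $\fq$, so that $K_\fq$
contains $M$. By Lemma~\ref{lem:pairs}(i), $\beta_1$ and $\beta_2$ are non-squares
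in $K_\fq$. Thus for $j=1$, $2$, Lemma~\ref{lem:count}(ii) applies to the
reductions of both $E_j$ and $F_j$. It shows that $2\tau_jb$ is a square in $K_\fq$
if and only if $2\tau_jb_j'$ is. Hence $\chi_{b_1'b_2'}$ is trivial on $W$. The
subgroup generated by $W$ is the common kernel of $\chi_\delta$ and
$\chi_{\kappa_1\kappa_2}$ in $\Gal(\Omega/M)$. So, modulo squares in $M$, the
element $b_1'b_2'$ lies in the group generated by $\delta$ and $\kappa_1\kappa_2$.
Therefore
\begin{equation}\label{eqn:sign}
\text{$b_1'b_2'\delta^{\epsilon}$ has constant sign, for some
$\epsilon\in\{0,1\}$.}
\end{equation}

Let $\xi_j=-A_j'+\tau_jb_j'\in L$, and let $\bar\xi_j$ be its conjugate over $K$.
The curve $F_j$ is $Y^2=X(X-\xi_j)(X-\bar\xi_j)$. We claim that
$L(\sqrt{\pm\xi_1\xi_2})/L$ is unramified at all finite places. Outside $2p$, good
reduction shows that $\xi_j$ has even valuation. At the prime of $L$ above $\fp$,
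the valuation of $\xi_j$ equals $\ord_\fp(B_j')$, which is odd, so $\xi_1\xi_2$ has
even valuation. At a prime above $2$, the maximal unramified extension of the
completion of $L$ is $U(\tau_1)=U(i)$. Here $\ord(\tau_jb_j'/A_j')\ge4$, as we saw
in the proof of Lemma~\ref{lem:F}. So $\xi_j$ lies in the square class of $-A_j'$,
and hence in that of $-T_ja$ by Lemma~\ref{lem:F}(iii). But $-1$, $T_j$ and the odd
integer $a$ are all squares in $U(i)$. This proves the claim.

The product $\xi_j\bar\xi_j=-T_j\kappa_j$ is totally negative. So at every real
place of $L$, the sign of $\xi_j$ is that of $\xi_j-\bar\xi_j=2\tau_jb_j'$.
Moreover
\begin{equation}\label{eqn:tan}
\tau_1\tau_2=\frac{2T_1}{1-T_1},\qquad 1-T_j=\frac{2\theta_j}{2+\theta_j}.
\end{equation}
By \eqref{eqn:sign}, one of $\pm\xi_1\xi_2$ therefore has the same signs as
$\theta_1(1+\theta_1)^\epsilon$. It is negative exactly at the places above those
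$\sigma_j$ with $j/p\in I$, where $I=(\frac14,\frac12)$ if $\epsilon=0$ and
$I=(\frac14,\frac13)$ if $\epsilon=1$.

Let $r$ be prime to $p$. We have
$1+\tau_r=\sqrt2\,\sin(\pi r/p+\pi/4)/\cos(\pi r/p)$. The numbers
$2\sin(\pi r/p+\pi/4)$ and $2\cos(\pi r/p)$ are units, since $4p$ and $2p$ are not
prime powers. So $(1+\tau_r)/(1+\tau_1)$ is a unit of $L$. By \eqref{eqn:tan}, its
norm to $K$ has the same signs as $\theta_r\theta_1$. Applying
Lemma~\ref{lem:rec} over $L$ gives
\[
\prod_{j/p\in I}\theta_{rj}\,\theta_j>0 .
\]
As $\theta_j<0$ for $j/p\in I$, the number of such $j$ with $\theta_{rj}>0$ is
even. This holds for every $r$, contradicting (b). \qed

\subsection*{Proof of Theorem~\ref{thm:2}}
Let $(x,y,z)$ be a non-trivial primitive solution to \eqref{eqn:main} with primes
$\ell$, $m>C_p$. By symmetry we may suppose $p\nmid y$. Theorem~\ref{thm:3},
applied to $(x^\ell,y,z)$ with exponent $m$, gives $\gcd(x,3q)>1$. Applied to
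$(y^m,x,z)$ with exponent $\ell$, it gives $\gcd(x,3q)=1$. This is a
contradiction. \qed

\section{Proof of Theorem~\ref{thm:1} and Corollary~\ref{cor:finite}}
\label{sec:density}

We show that each of (a), (b), (c) holds for almost all the primes for which it is
required. The following consequence of the prime number theorem in progressions
will be used twice.

\begin{quote}
$(*)$ Fix a reduced residue class modulo $n$. Let $\mathcal{R}$ be a set of primes
not dividing $n$ with $\sum_{r\in\mathcal{R}}1/r=\infty$, and choose a non-zero
class modulo each $r\in\mathcal{R}$. Then almost all primes in the fixed class lie
in at least one of the chosen classes.
\end{quote}

\noindent Indeed, the proportion avoiding the chosen classes for $r\le R$ is
$\prod(1-1/(r-1))$, and this tends to $0$ as $R\to\infty$.

\begin{lem}\label{lem:a}
Condition \textup{(a)} holds for almost all primes $p$.
\end{lem}
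\begin{proof}
Let $t=d-J+1$ be the number of factors in the product in (a). If $t$ is odd we
take $u=-1$. Suppose $t$ is even, and put $\alpha=2t/p\in(0,1)$. We shall take
$u=(\zeta^r-\zeta^{-r})/(\zeta-\zeta^{-1})$ for some positive integer $r$ prime to
$p$. With $n=p-2j$ we have
$\sigma_j(u)=(-1)^{r-1}\sin(\pi rn/p)/\sin(\pi n/p)$. So the product has sign
$(-1)^{S(p,r)}$, where for odd $h>0$ prime to $r$ we write
\[
S(h,r)=\sum_{\substack{0<n<\alpha h\\ n\text{ odd}}}
\left\lfloor\frac{rn}{h}\right\rfloor .
\]
This sum counts pairs $(n,k)$ with $1\le k<rn/h$. For a fixed $k<\alpha r$, the
number of odd $n$ that are too small is $\lfloor kh/(2r)+1/2\rfloor$. Hence,
whenever the sum has an even number of terms,
\begin{equation}\label{eqn:flip}
(-1)^{S(h,r)}=\prod_{1\le k<\alpha r}\sgn\cos\frac{\pi kh}{2r}.
\end{equation}
The right-hand side depends only on $\pm h$ modulo $4r$. Fix a large number $R_0$.
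We split the values of $\alpha$ into three ranges.

\emph{Suppose $1/\alpha\ge\sqrt{p/2}$}, that is, $4t^2\le2p$. Take
$r=\lceil p/(2t-1)\rceil$. Then $r(2t-3)<p<r(2t-1)<2p$, so $S(p,r)=1$.

\emph{Suppose $1/\alpha\le R_0$.} Choose an odd $h$ with $3<\alpha h<5$, so that
$5\le h<5R_0$. For any odd prime $r\equiv(h+1)/2\pmod h$, the number
$S(h,r)=\lfloor r/h\rfloor+\lfloor3r/h\rfloor$ is odd. By \eqref{eqn:flip},
$S(p,r)$ is odd too if $p\equiv\pm h\pmod{4r}$. By $(*)$, applied to each class
modulo $4$, almost all $p$ satisfy such a congruence for some $r$. There are only
finitely many $h$, so almost all $p$ satisfy (a) throughout this range.

\emph{Suppose $R_0<1/\alpha<\sqrt{p/2}$}, with $X<p\le2X$ and $X$ large. Let $R$ be
the least power of $4/3$ with $R\ge1/\alpha$, so that $R_0<R<\frac43\sqrt X$. Let
$\mathcal{R}$ be the set of primes in $(R,\frac43R]$. For $r\in\mathcal{R}$ we have
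$1<\alpha r<2$. So if (a) fails for this $\alpha$, then \eqref{eqn:flip} gives
\begin{equation}\label{eqn:cos}
\cos(\pi p/2r)>0\qquad\text{for all $r\in\mathcal{R}$.}
\end{equation}
The involution $h\mapsto2r-h$ preserves the odd classes modulo $4$ and changes the
sign of $\cos(\pi h/2r)$. So once $p$ is fixed modulo $4$, condition
\eqref{eqn:cos} removes $\nu(r)=(r+1)/2$ classes modulo each $r\in\mathcal{R}$. For
the other primes $r\le Q=10\sqrt X$ we remove the class $0$, and put $\nu(r)=1$. By
the large sieve \citep[Theorem 7.14]{IK}, the number of $p$ satisfying
\eqref{eqn:cos} is $O(X/H)$, where
\[
H=\sum_{n\le Q}\mu^2(n)\prod_{r\mid n}\frac{\nu(r)}{r-\nu(r)}
\ \ge\ \#\mathcal{R}\sum_{\substack{n\le Q/2R\\ (n,\Pi)=1}}
\frac{\mu^2(n)}{\varphi(n)}
\ \gg\ \frac{R}{\log R}\,\log\frac{Q}{2R}.
\]
Here $\Pi$ is the product of the primes in $\mathcal{R}$, and we have used the
standard lower bound $(\varphi(\Pi)/\Pi)\log(Q/2R)$ for the last sum. We now sum
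over the powers $R$ of $4/3$, separating $R\le X^{1/4}$ from $R>X^{1/4}$. The
number of $p\in(X,2X]$ for which (a) fails in this range is
\[
\ll\frac{\log R_0}{R_0}\cdot\frac{X}{\log X}+X^{3/4}\log X,
\]
with an absolute implied constant. Letting $R_0\to\infty$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:b}
Condition \textup{(b)} holds for almost all primes $p\equiv\pm1\pmod8$.
\end{lem}
\begin{proof}
Let $N_I(h,r)$ be the number of integers $j$ with $j/h\in I$ and
$\cos(2\pi rj/h)>0$. It depends only on $r$ modulo $h$. The set
$\{s\in I:\cos(2\pi rs)>0\}$ is a disjoint union of open intervals with endpoints
in $\frac1{12r}\Z$, so the parity of $N_I(h,r)$ depends only on $h$ modulo $24r$.
The table lists the $j$ counted by $N_I(h,r_0)$ for four pairs $(h,r_0)$.
\[
\begin{array}{c|cccc}
(h,r_0) & (7,3) & (17,3) & (23,6) & (25,4)\\ \hline
I=(1/4,1/2) & 2 & 5,6,7 & 7,8,11 & 7,11,12\\
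I=(1/4,1/3) & 2 & 5 & 7 & 7
\end{array}
\]
All the counts are odd. So $p$ satisfies (b) if $p\equiv h\pmod{24r}$ for one of
these pairs and some prime $r>25$ with $r\equiv r_0\pmod h$. Every prime
$p\equiv\pm1\pmod8$ is congruent modulo $24$ to one of the four values of $h$. The
lemma now follows from $(*)$.
\end{proof}

\begin{lem}\label{lem:c}
Condition \textup{(c)} holds for almost all primes $p$.
\end{lem}
\begin{proof}
The main theorem of \citet{BFI} gives
\[
\sum_{4\sqrt Y<n\le16\sqrt Y}\left|\pi(Y;n,1)-\frac{\pi(Y)}{\varphi(n)}\right|
\ll\frac{Y(\log\log Y)^{O(1)}}{(\log Y)^3}.
\]
Take $Y=X^2/4$. If (c) fails for a prime $p\in(X,2X]$, then
$\pi(Y;2p,1)=\pi(Y;4p,1)$. The moduli $2p$ and $4p$ then contribute at least
$\pi(Y)/(2p-2)\gg X/\log X$ to the sum. So the number of such $p$ is at most
$X(\log\log X)^{O(1)}/(\log X)^2$.
\end{proof}

Theorem~\ref{thm:1} follows from Theorem~\ref{thm:2} and these three lemmas, with
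$\cP$ the set of admissible primes.

\subsection*{Proof of Corollary~\ref{cor:finite}}
Choose prime divisors $\ell'\mid\ell$ and $m'\mid m$. By Theorem~\ref{thm:1} we may
suppose, by symmetry, that $m'\le C_p$. We obtain a primitive solution of signature
$(2,2m',p)$. There are finitely many such signatures, and by \citep{DG} each has
finitely many primitive solutions. So there are finitely many possibilities for
$(x^\ell,y^m,z)$. By a theorem of \citet{Lebesgue}, the equation $1+w^2=z^p$ has no
integer solutions with $w\ne0$. Hence $|x|$, $|y|>1$, and $\ell$, $m$ are bounded
as well. \qed

\medskip
\noindent\textbf{Examples.}
If $\Q(\zeta)$ has odd class number, then $K$ has odd narrow class number, so it
has units of every signature and (a) holds. This applies to $p=19$ and $p=23$. For
$p=23$, condition (b) holds with $r=6$ by the table above, and (c) holds with
$q=47$. For $p=29$ the class number is even, but $S(29,r)$ is odd on taking
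$r=10$, $5$, $3$ for $t=2$, $4$, $6$ respectively, and $r=2$ for even $t\ge8$. So
$19$, $23$ and $29$ are admissible.

\medskip
\noindent\textbf{Remark.}
We have not proved Theorem~\ref{thm:1} for every prime $p$, and the bound on
$\max(\ell,m)$ in Corollary~\ref{cor:finite} is ineffective, since \citep{DG}
relies on Faltings' theorem. Heuristically, all sufficiently large primes should be
admissible. A failure of (a) or (b) requires about $p/2$ apparently unrelated
lattice point counts to be even at the same time, and the least prime in a
progression modulo $4p$ is conjectured to be $O(p^{1+\varepsilon})$. We are unable
to turn this into a proof.

\end{document}
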